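\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\ra}{\rightarrow}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TV}{\textnormal{\tiny TV}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Cutoffs on abelian extensions]{Cutoffs for random walks on abelian extensions of finite groups}
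\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study lazy symmetric random walks with boundedly many generators on a finite group $G$ with an abelian normal subgroup $V$. The generators are arbitrary and the extension need not split. Suppose that the mixing time on $G$ exceeds that on $G/V$ by a factor polylogarithmic in $|G/V|$ and in the mixing time. We prove that total variation cutoff, pre-cutoff and Peres' product condition are then equivalent. They fail exactly when $G$ has a quotient of moderate growth whose squared diameter is comparable to the mixing time. It follows that Peres' criterion is correct up to a power of a logarithm on all metabelian groups. As an illustration, every generating set of bounded size gives a cutoff on the lamplighter groups over tori of dimension at least three, over Heisenberg groups and over non-abelian simple groups.
\end{abstract}

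\maketitle

\section{Introduction}

Let $(G,Q,U)$ denote the random walk on a finite group $G$ with step distribution $Q$ and uniform distribution $U$. We always assume that $Q$ is symmetric, that $Q(id)\ge 1/2$, and that the support $E$ of $Q$ generates $G$. Put $\eta=\min\{Q(x)\,|\,x\in E\}$, and let $X_t$ be the position after $t$ steps from $id$, with law $Q^{(t)}$. The distance to equilibrium and the mixing times are
\[
 d_{\TV}(t)=\|Q^{(t)}-U\|_{\TV},\qquad T(\epsilon)=\min\{t\ge0\,|\,d_{\TV}(t)\le\epsilon\},\qquad T=T(1/4).
\]
The spectral gap is denoted by $\lambda$. A family $\mathcal F=(G_n,Q_n,U_n)_{n=1}^\infty$ has a \emph{cutoff} if $T_n(\epsilon)/T_n\ra1$ for all $\epsilon\in(0,1)$. A cutoff forces the \emph{product condition} $T_n\lambda_n\ra\infty$, and Peres proposed in 2004 that the converse should hold for natural families. An example of Pak, in which the walk jumps to a uniform element with a small probability, shows that the steps must be restricted; see \cite[Chapter 18]{LP17}. We consider families with $\inf_n\eta_n>0$, such as lazy simple random walks on Cayley graphs of bounded degree.

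The classical obstruction to a cutoff is geometric. Let $\rho$ be the least $m\ge1$ with $E^m=G$. The group has \emph{$(A,d)$-moderate growth} if $|E^m|\ge A^{-1}(m/\rho)^d|G|$ for $1\le m\le\rho$.

\begin{prop}[Diaconis and Saloff-Coste \cite{DS94}]\label{p-ds}
If $G$ has $(A,d)$-moderate growth, then $T\le C\rho^2$ and $\lambda\le C/\rho^2$, with $C=C(A,d,\eta)$. A nilpotent group has $(A,d)$-moderate growth with $A,d$ depending only on its class and on $|E|$.
\end{prop}

Chen and Kumagai \cite{CK} studied products of such walks. They showed that cutoff, pre-cutoff, the product condition and a condition on diameters are equivalent. Salez \cite{S24} approached cutoff through the concentration of $\log Q^{(t)}(X_t)$, for chains of non-negative curvature. Recently, Hermon, Huang and Salez \cite{HHS} established Peres' criterion on nilpotent groups under a degree condition. Blachar, Hermon and Salez \cite{BHS} established it on abelian groups when $1/\eta=O(\log|G|)$. In these three characterizations, a cutoff can occur only if the number of generators diverges.

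With boundedly many generators, basic examples of cutoff come from lamplighter groups. For the usual generators, $\Z_2\wr\Z_n^d$ has no cutoff when $d=1$ \cite{HJ97}, and has one when $d=2$ \cite{PR04} and when $d\ge3$ \cite{MP12}. The proofs identify the mixing time through the set of sites not yet visited. Such a description is not available for other generators, or for other modules in place of the lamps.

The aim of this article is to characterize cutoffs on abelian extensions, for arbitrary generators and without computing the mixing time. Theorem \ref{t-main} shows that, when $G$ mixes somewhat more slowly than its quotient by an abelian normal subgroup, Peres' criterion holds and moderate growth is the only obstruction. Here are two consequences.

\begin{prop}\label{p-wreath}
Let $W$ be a non-trivial finite abelian group. Let $B_n$ be $\Z_n^d$ with $d\ge3$ fixed, or the Heisenberg group mod $n$, or a non-abelian simple group with $|B_n|\ra\infty$. For any symmetric generating sets of bounded size, the lazy simple random walks on $W\wr B_n$ have a cutoff.
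\end{prop}

\begin{prop}\label{p-metabelian}
Let $G_n$ be metabelian, $|G_n|\ra\infty$ and $\inf_n\eta_n>0$. If $T_n\lambda_n\ge(\log T_n)^{41}$ for large $n$, then $\mathcal F$ has a cutoff.
\end{prop}

Table \ref{tab} outlines the proof. Its main tool is a sharp threshold argument in the tradition of Friedgut and Bourgain \cite{F99}, based on hypercontractivity for global functions \cite{KLLM,KLM}. One has to exclude that a few rare pieces of the trajectory do the work of Pak's jump. The action of the quotient shows that such pieces would be equally effective at every location. Cutting them at stopping times then shows that a typical piece would be effective as well, which is impossible over a long period.

\begin{table}[h]
\caption{The steps of the proof}\label{tab}
\begin{tabular}{l}
{\bf The density of the walk is bounded with positive probability}\\
\qquad$\Downarrow$\quad(Propositions \ref{p-threshold} and \ref{p-coarse})\\
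{\bf Slightly later, its logarithm is polylogarithmic with high probability}\\
\qquad$\Downarrow$\quad(Lemmas \ref{l-length} and \ref{l-decouple})\\
{\bf The walk is close to a sum of independent pieces}\\
\qquad$\Downarrow$\quad(Proposition \ref{p-threshold} again)\\
{\bf Slightly later, the density is bounded in probability}\\
\qquad$\Downarrow$\quad(Spectral gap and Jordan's theorem)\\
{\bf Cutoff, or a large quotient of moderate growth}
\end{tabular}
\end{table}

The main theorems and their applications are in Section \ref{s-main}, the proofs occupy Section \ref{s-proof}, and three auxiliary lemmas are left to the appendix. We write $x^+=\max\{x,0\}$. The symbols $O$, $o$ and $\sim$ refer to $n\ra\infty$, and the index $n$ is usually dropped.

\section{Main theorems and applications}\label{s-main}

\subsection{Framework and main theorem}

We use the weak form of pre-cutoff from \cite{CK}.

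\begin{defn}
The family $\mathcal F$ has a pre-cutoff if, for some $t_n>0$ and $0<a<a'$,
\[
 \liminf_{n\ra\infty} d_{n,\TV}(\lfloor at_n\rfloor)>0,\qquad \lim_{n\ra\infty} d_{n,\TV}(\lceil a't_n\rceil)=0.
\]
\end{defn}

From now on,
\begin{equation}\label{eq-standing}
 |G_n|\ra\infty,\qquad\inf_n\eta_n>0,\qquad V_n\text{ is an abelian normal subgroup of }G_n.
\end{equation}
Since $|E|\le1/\eta$ and $|E^T|\ge\frac34|G|$, we have $\log|G|=O(T)$, and so $T\ra\infty$. Quotients of $G$ are equipped with the images of $Q$ and $E$. Let $B=G/V$, let $T_B$ be the larger of $1$ and the mixing time of $B$, and set
\[
 L=\log|B|+\log T.
\]
Our hypothesis is that
\begin{equation}\label{eq-sep}
 T\ge T_B\,L^{40}\qquad\text{for all large }n.
\end{equation}

\begin{thm}\label{t-main}
Under (\ref{eq-standing}) and (\ref{eq-sep}), the following are equivalent.
\begin{itemize}
\item[(i)] $\mathcal F$ has a cutoff.
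\item[(ii)] $\mathcal F$ has a pre-cutoff.
\item[(iii)] $T_n\lambda_n\ra\infty$.
\item[(iv)] For all fixed $A,d$, the largest diameter of a quotient of $G_n$ with $(A,d)$-moderate growth is $o(\sqrt{T_n})$.
\end{itemize}
If they fail, then there are $M$ and $c>0$ such that, for infinitely many $n$, some quotient of $G_n$ embeds in $\mathrm{GL}_M(\mathbb C)$ and has diameter at least $c\sqrt{T_n}$.
\end{thm}

This is deduced from the next statement, which does not involve the spectral gap.

\begin{thm}\label{t-tight}
Assume (\ref{eq-standing}) and (\ref{eq-sep}). Fix $\epsilon,\delta\in(0,1/4)$ and put $t_0=\max\{T(1-\epsilon),\lceil\delta T\rceil\}$. There are times $t_1\sim(1+4\delta)t_0$ such that, for every sequence $Y\ra\infty$,
\[
 \Prob\big(|G|\,Q^{(t_1)}(X_{t_1})>e^Y\big)\ra0.
\]
\end{thm}

\begin{rem}
(1) The exponent in (\ref{eq-sep}) has not been optimized. We do not know whether (\ref{eq-sep}) can be dropped for metabelian groups.

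(2) Peres also conjectured that all transitive expanders of bounded degree have a cutoff; see \cite{A26}. We do not settle this. For Cayley expanders, Theorem \ref{t-main} applies when $\log|B|\le(\log|G|)^{1/42}$.

(3) By \cite{CS13}, the cutoffs obtained here also hold in continuous time.
\end{rem}

\subsection{Applications}

We use the following standard bounds, valid for each of our walks and its quotients \cite{DS93,LP17}:
\begin{equation}\label{eq-standard}
 (1-\lambda)^t\le2d_{\TV}(t),\quad d_{\TV}(kT)\le2^{-k},\quad\lambda\ge\eta/\rho^2,\quad T\le\lceil\lambda^{-1}\log(4|G|)\rceil.
\end{equation}
Let $\rho_B\ge1$ be the diameter of $B$.

\begin{thm}\label{t-app}
Assume (\ref{eq-standing}).
\begin{itemize}
\item[(1)] Suppose that $B_n$ has $(A,d)$-moderate growth with $A,d$ fixed. If $T\ge\rho_B^2(\log T)^{41}$, then (\ref{eq-sep}) holds. If $T\lambda\ge(\log T)^{41}$, then $\mathcal F$ has a cutoff.
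\item[(2)] If $\log|V|\ge\rho_B^{2+a}(1+\log|B|)^{42}$ for a fixed $a>0$, then (\ref{eq-sep}) holds.
\item[(3)] Suppose that (\ref{eq-sep}) holds and that, for each $M$, the images of $V_n$ under homomorphisms $G_n\ra\mathrm{GL}_M(\mathbb C)$ have bounded order. Then $\mathcal F$ has a cutoff. The condition on the images holds whenever $V_n$ has bounded exponent.
\end{itemize}
\end{thm}

\begin{proof}
For (1), Proposition \ref{p-ds} gives $T_B=O(\rho_B^2)$ and $\rho_B^2=O(1/\lambda)$. Either hypothesis therefore yields $\rho_B^2(\log T)^{41}=O(T)$. As $|B|\le A|E|\rho_B^d$, we have $L=O(\log T)$, and (\ref{eq-sep}) follows. The second hypothesis also gives (iii).

For (2), (\ref{eq-standard}) gives $T_BL^{40}=O\big(\rho_B^2(1+\log|B|)^{41}(\log T)^{40}\big)$. Since $\log|V|=O(T)$, the hypothesis implies $\rho_B^2(1+\log|B|)^{41}=O(T^{1-a'})$ for some $a'>0$.

For (3), suppose that there is no cutoff, and let $G'\subset\mathrm{GL}_M(\mathbb C)$ be the quotients given by Theorem \ref{t-main}. The image $V'$ of $V$ has bounded order. By Jordan's theorem and Lemma \ref{l-va}, the quotient $G'/V'$ of $B$ has moderate growth with fixed constants. Its diameter $\rho'$ is thus $O(\sqrt{T_B})$, by Proposition \ref{p-ds} and (\ref{eq-standard}). Now $V'$ is generated by words of length at most $2\rho'+1$. Hence $G'$ has diameter at most $\rho'+(2\rho'+1)|V'|=o(\sqrt T)$, a contradiction. The last assertion follows by simultaneous diagonalization.
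\end{proof}

Proposition \ref{p-metabelian} is part (1) with $V=[G,G]$. The same argument covers abelian extensions of nilpotent groups of bounded class.

\subsection{Examples}

\begin{ex}[Wreath products]
For $G=W\wr B$, take $V=W^B$. By Theorem \ref{t-app}(2) and (3), there is a cutoff as soon as $\rho_B\le|B|^{1/2-a}$ for a fixed $a>0$. Every generating set of bounded size gives $\Z_n^d$ a diameter $O(n)$. The same holds for the Heisenberg group of order $n^3$, whose centre is generated by the commutators of the generators. Non-abelian simple groups have diameter $|B|^{o(1)}$ for all generating sets \cite{BT16}. This proves Proposition \ref{p-wreath}.
\end{ex}

\begin{ex}[Homology covers]
Write $B=F/R$ with $F$ free of fixed rank $r\ge2$, and let $G=F/[R,R]R^2$. Then $V\cong\Z_2^{(r-1)|B|+1}$. Again there is a cutoff whenever $\rho_B\le|B|^{1/2-a}$.
\end{ex}

\begin{ex}[Affine groups]
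Let $G=\Z_p\rtimes C$, where $p$ is prime and $C\subset\Z_p^\times$ satisfies $|C|\ra\infty$ and $|C|\le(\log p)^{1/2-a}$. Every representation of dimension less than $|C|$ is trivial on $V=\Z_p$. So all generating sets of bounded size give a cutoff.
\end{ex}

\section{Construction of the proof}\label{s-proof}

Throughout this section, (\ref{eq-standing}) and (\ref{eq-sep}) are in force and $\epsilon,\delta,t_0$ are as in Theorem \ref{t-tight}. Constants may depend on $\inf\eta_n,\epsilon,\delta$ and on any parameter declared fixed. Note that $\delta T\le t_0\le T$.

\subsection{Technical supports: segments and deficiencies}

A quantity is \emph{negligible} if it is $O(e^{-cL^2})$ for some $c>0$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Since $L\ge\log T$, we may intersect $T^{O(1)}$ such events. Write $\bar g$ for the image of $g$ in $B$ and set $\tau=T_B\lceil L^2\rceil$. By (\ref{eq-standard}),
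\begin{equation}\label{eq-tau}
 \max_{s\ge\tau,\;b\in B}\big|\,|B|\,\Prob(\bar X_s=b)-1\big|\quad\text{is negligible.}
\end{equation}

We write $V$ additively, with $p\cdot v$ for the action of $p\in B$ by conjugation. Fix a section $\sigma:B\ra G$, and define $\xi(b,g)=\sigma(b)g\sigma(b\bar g)^{-1}\in V$. With $z(p,b)=\sigma(pb)\sigma(b)^{-1}\sigma(p)^{-1}\in V$, one has
\begin{equation}\label{eq-cocycle}
\begin{aligned}
 \xi(b,gh)&=\xi(b,g)+\xi(b\bar g,h),\\
 \xi(pb,g)&=p\cdot\xi(b,g)+z(p,b)-z(p,b\bar g).
\end{aligned}
\end{equation}

A \emph{segment} $\gamma$ consists of a start $b\in B$ and a word of some length $\ell$ in the letters of $E$. If the word has product $g$, we set $\xi(\gamma)=\xi(b,g)$ and call $(b,b\bar g,\ell)$ the \emph{mark} of $\gamma$. A \emph{bridge} with a given mark is a word of $\ell$ independent $Q$-distributed letters, conditioned to have that mark. Let $\nu_\gamma$ be the law of $\xi$ for a bridge with the mark of $\gamma$. For a finite family $\cA$ of segments, let $\nu_\cA$ be the convolution of the measures $\nu_\gamma$, $\gamma\in\cA$, and put
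\[
 S_\cA=\sum_{\gamma\in\cA}\xi(\gamma),\qquad D(\cA)=\log\big(|V|\,\nu_\cA(S_\cA)\big),\qquad\Gamma_\cA(\cB)=D(\cA)-D(\cA\cup\cB).
\]
We call $D(\cA)$ the \emph{deficiency} of $\cA$. It is at most $\log|V|=O(T)$. By (\ref{eq-cocycle}), it is invariant under \emph{translation}, that is, under multiplying all starts on the left by the same $p\in B$.

A random family with non-random lengths is \emph{regular} if its words are independent bridges given the marks. In that case $S_\cA$ has conditional law $\nu_\cA$. A \emph{part} of a family is obtained by cutting its segments at prescribed places and discarding prescribed pieces. Parts of regular families are regular.

A segment is \emph{free} if its start is uniform and its letters have law $Q$, all independently. A free family consists of independent free segments, and is regular. By (\ref{eq-tau}), pieces of a free segment that are separated by at least $\tau$ steps form a free family, up to a negligible error in total variation. We use this without further comment.

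A free segment $\gamma$ of length $t\ge t_0$ and product $X_t$ satisfies
\begin{equation}\label{eq-start}
 D(\gamma)=\log\big(|G|Q^{(t)}(X_t)\big)+o(1),\qquad\Prob\big(D(\gamma)\le1+\log(2/\epsilon)\big)\ge\epsilon/2.
\end{equation}
The first relation is (\ref{eq-tau}). The second follows from
\[
 \E\min\{1,(|G|Q^{(t)}(X_t))^{-1}\}=1-d_{\TV}(t)\ge\epsilon.
\]

Part (b) of the next lemma is a pointwise form of an inequality of Kaimanovich and Vershik \cite{KV83}.

\begin{lem}\label{l-point}
For regular families and $x>0$, each inequality below fails with probability at most $e^{-x}$.
\begin{itemize}
\item[(a)] $D(\cA)\ge-x$; and $D(\cA)\le D(\cB)+x$ if $\cB$ is a part of $\cA$.
\item[(b)] $\Gamma_\cA(\cB\cup\cC)\le\Gamma_\cA(\cB)+\Gamma_\cA(\cC)+x$, if $\cA\cup\cB\cup\cC$ is a regular disjoint union.
\item[(c)] $D(\cA')\le D(\cA)+r\log|B|+x$, if $\cA'$ is obtained by cutting $\cA$ at $r$ prescribed places.
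\end{itemize}
\end{lem}

\begin{proof}
In each case we apply Markov's inequality. Clearly $\E e^{-D(\cA)}\le1$. If $\cB\cup\cC$ is the cut version of $\cA$, then, given its marks,
\[
 \E e^{D(\cA)-D(\cB)}\le\sum_{u,v}\nu_\cC(v)\nu_\cA(u+v)=1.
\]
For (b), abbreviate unions by juxtaposition. Given the marks, the expectation of $\exp\{\Gamma_\cA(\cB\cC)-\Gamma_\cA(\cB)-\Gamma_\cA(\cC)\}$ is at most
\[
 \sum_{u,v,w}\nu_\cB(v)\nu_\cC(w)\frac{\nu_{\cA\cB}(u+v)\nu_{\cA\cC}(u+w)}{\nu_{\cA\cB\cC}(u+v+w)}.
\]
For fixed $y=u+v+w$, the sums over $w$ and over $v$ each produce a factor $\nu_{\cA\cB\cC}(y)$. So the total is at most $1$. For (c), let $\pi$ be the conditional probability of the observed $r$ cut positions, given the marks of $\cA$. Then $\nu_\cA\ge\pi\nu_{\cA'}$ and $\E[1/\pi]\le|B|^r$.
\end{proof}

\subsection{A sharp threshold for independent segments}

Let $\gamma_1,\gamma_2,\dots$ be independent free segments of a common length $\ell$. Put
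\[
 \cA_m=\{\gamma_1,\dots,\gamma_m\},\qquad D_m=D(\cA_m),\qquad F_m=\exp(-D_m^+/Y),
\]
where $Y\ra\infty$.

\begin{prop}\label{p-threshold}
Let $J\ra\infty$ and $J_1\le(1-c)J$ with $c>0$ fixed. Assume the following.
\begin{itemize}
\item[(H1)] $\liminf\Prob(D_{J_1}\le y)>0$ for some $y=o(Y)$.
\item[(H2)] For all fixed $j,K\ge1$ and $\theta,\beta>0$, all but $o(J)$ of the integers $m\in[J_1,J]$ satisfy
\[
 \Prob\Big(\Prob\big(|F_{m+j}-F_m|>\theta\,\big|\,\gamma_{m+1},\dots,\gamma_{m+j}\big)>\beta\Big)\le J^{-K}.
\]
\end{itemize}
Then $\Prob(D_J>Y)\ra0$.
\end{prop}

\begin{proof}
Set $\alpha=1/Y$, $W_m=e^{-D_m}$ and $\Delta_m=F_m-F_{m-1}$. Given $S_{\cA_m}$ and the marks of $\cA_m$, Bayes' formula shows that the conditional mean of $W_{m-1}$ is at most $W_m$. Since $F_m=\min\{W_m,1\}^\alpha$, Lemma \ref{l-bregman} gives
\begin{equation}\label{eq-diss}
 \E\frac{\Delta_m^2}{\alpha+|\Delta_m|}\le4(\E F_m-\E F_{m-1}).
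\end{equation}
In particular, $\E F_m$ is non-decreasing. For at least half of the $m\in(J_1,J]$, the right side of (\ref{eq-diss}) is at most $C/J$, with $C$ depending only on $c$.

Fix $k,k',\theta,\beta$. Choose such an $m$ for which, moreover, the bound in (H2) holds at each of $m-1,\dots,m-k'-1$, for all $j\le k'+1$, with parameters $k'+2,\theta/2,\beta/2$. Write $\Delta=\Delta_m$. By (\ref{eq-diss}),
\begin{equation}\label{eq-three}
\begin{gathered}
 m\E\Delta^2\le 2C,\qquad m\E[\Delta^2;|\Delta|\le\theta]\le C(\alpha+\theta),\\
 m\Prob(|\Delta|>\theta)\le2C/\theta^2.
\end{gathered}
\end{equation}

Let $I\subset\{1,\dots,m-1\}$ with $|I|\le k'$. Compare both $F_m$ and $F_{m-1}$ with the same function of the segments outside $I\cup\{m\}$. By (H2) and exchangeability,
\[
 \Prob\big(|\Delta|>\theta\,\big|\,\gamma_i,\ i\in I\cup\{m\}\big)\le\beta,
\]
except with probability $2J^{-k'-2}$. Let $\Omega$ be the event that this inequality holds for every such $I$, so that $\Prob(\Omega^c)=O(J^{-2})$. The function $f=\Delta\mathbf 1_{\{|\Delta|>\theta\}}\mathbf 1_\Omega$ satisfies $\E[f^2\,|\,\gamma_i,\,i\in I]\le\beta$ everywhere, for every set $I$ of at most $k'$ indices.

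Consider now the Efron--Stein decomposition in $\gamma_1,\dots,\gamma_m$, and write $\Delta^{\le k}$ for the sum of the components of $\Delta$ of degree at most $k$. The function $F_m$ is symmetric, and its components involving $\gamma_m$ are those of $\Delta$. Hence
\[
 \operatorname{Var}F_m\le\frac mk\|\Delta\|_2^2+m\|\Delta^{\le k}\|_2^2.
\]
Split $\Delta$ into $f$, its restriction to $\{|\Delta|\le\theta\}$, and a remainder supported on $\Omega^c$. By (\ref{eq-three}) and Lemma \ref{l-global},
\[
 \operatorname{Var}F_m\le6C\Big(\frac1k+\theta+\frac{8^k(\beta+4^{-k'})^{1/4}}{\theta^2}\Big)+o(1).
\]
This can be made arbitrarily small by choosing first $k,\theta$ and then $k',\beta$.

By (H1) and Lemma \ref{l-point}(a) with $x=\sqrt Y$, we have $F_m\ge1-o(1)$ with probability bounded away from zero. Chebyshev's inequality then forces $\E F_m$ to be arbitrarily close to $1$. Thus $\E F_J\ra1$, which is the claim.
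\end{proof}

\subsection{A polylogarithmic bound on the deficiency}

\begin{prop}\label{p-coarse}
Let $L^3\le J\le L^8$ and $(1+\delta)t_0\le J\ell=O(t_0)$. Then $\Prob(D_J>JL^3)\ra0$.
\end{prop}

\begin{proof}
We apply Proposition \ref{p-threshold} with
\[
 Y=JL^3,\qquad J_0=\lceil t_0/\ell\rceil,\qquad J_1=J_0+\lceil\delta J_0/2\rceil.
\]
Then $J=O(J_0)$ and $J_1\le(1-c)J$. Lemma \ref{l-point} is used with $x=L^2$.

\smallskip
\emph{Step 1: verification of (H1).}
Let $\gamma$ be a free segment of length $J_0\ell$. We must open gaps in $\gamma$ to make its pieces independent, and compensate for them with additional segments. Put $R=\lceil L^2\rceil$ and $y=JL^2$. By (\ref{eq-sep}), $R^2\tau=o(\ell)$.

For $1\le k\le R+1$, let $\cN_k$ consist of the pieces of $\gamma$ on the time intervals $[i\ell-k\tau,i\ell+k\tau]$, $1\le i<J_0$. Let $\cP_k$ consist of the $J_0$ complementary pieces. Independently of $\gamma$, let $\emptyset=\cE_0\subset\cE_1\subset\dots\subset\cE_R$ be free families, where $\cE_r$ has $rJ_0$ segments of length $2R\tau$. Define
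\[
 w(k,r)=y+D(\cP_k\cup\cE_r)^+,
\]
so that $0\le\log w(k,r)=O(L)$. By Lemma \ref{l-point}(a), both
\begin{equation}\label{eq-ratios}
 \log\frac{w(k+1,r)}{w(k,r)}\qquad\text{and}\qquad\log\frac{w(k+1,r)}{w(k+1,r+1)}
\end{equation}
are at least $-1/J$ w.o.p. By telescoping, their expectations have average $O(L/R)=o(1)$ over $1\le k\le R$ and $0\le r<R$. We may therefore choose $(k,r)$ so that both tend to $0$ in probability.

Let $\cA=\cP_{k+1}\cup\cE_r$. The segments of $\cN_k$ are separated from those of $\cP_{k+1}$ by $\tau$ steps. Up to a negligible error, $(\cA,\cN_k)$ thus has the same law as $\cA$ together with a part of $\cE_{r+1}\setminus\cE_r$. From Lemma \ref{l-point}(a) and the choice of $(k,r)$, we get
\[
 \Gamma_\cA(\cN_k)^+/w(k,r)\ra0\quad\text{in probability.}
\]
Let $\cC$ consist of the separating pieces of length $\tau$. Then $\cA\cup\cC$ is a cut version of $\cP_k\cup\cE_r$, while $\cP_{k+1}\cup\cN_k\cup\cC$ is $\gamma$ cut at fewer than $4J_0$ places. By Lemma \ref{l-point}, w.o.p.,
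\begin{align*}
 D(\cP_k\cup\cE_r)&\le D(\cA\cup\cC)+L^2\le D(\cA\cup\cN_k\cup\cC)+\Gamma_\cA(\cN_k)+2L^2\\
 &\le D(\gamma)+\Gamma_\cA(\cN_k)+O(JL).
\end{align*}
As $JL=o(y)$, (\ref{eq-start}) shows that $D(\cP_k\cup\cE_r)\le y$ with probability at least $\epsilon/2-o(1)$.

Finally, $\cP_k\cup\cE_r$ is distributed as a part of $\cA_{J_1}$, up to a negligible error. Indeed, the first $J_0$ segments supply $\cP_k$. Each of the other segments contains $\lfloor\ell/((2R+1)\tau)\rfloor$ separated pieces of length $2R\tau$, and this number is much larger than $R$. So (H1) holds with the bound $2y=o(Y)$.

\smallskip
\emph{Step 2: verification of (H2).}
Fix $j,K$, put $r=2K+2$, and fix $\theta,\beta>0$ with $3rj\theta\le1/2$. Let $w_m=Y+D_m^+$. The variables $\log(w_m/w_{m+1})$ are at least $-L^2/Y$ w.o.p., and their sum over $m\in[J_1,J]$ is $O(L)$. Their positive parts therefore have total expectation $O(L)$. Consequently, for all but $O(L\sqrt J)=o(J)$ values of $m$,
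\begin{equation}\label{eq-typical}
 \Prob\big(\Gamma_{\cA_m}(\gamma_{m+1})>\theta w_m/2\big)\le2J^{-1/2}.
\end{equation}
Here we also used that $D_{m+1}\ge-L^2$ w.o.p. Fix such an $m$.

For a deterministic segment $u$, let
\[
 \omega_\theta(u)=\Prob\big(\Gamma_{\cA_m}(u)>\theta w_m\big).
\]
By translation invariance, \emph{this depends only on the word of $u$, not on its start}. Call a word \emph{light} if $\omega_\theta(u)\le\beta$.

W.o.p., every prefix $u$ of $\gamma_{m+1}$ satisfies $\Gamma_{\cA_m}(u)\le\Gamma_{\cA_m}(\gamma_{m+1})+L^2$. Outside a negligible set of values of $\gamma_{m+1}$, it follows that $\omega_\theta(u)\le\omega_{\theta/2}(\gamma_{m+1})+o(1)$ for all prefixes. By (\ref{eq-typical}), the probability that some prefix is not light is $O(J^{-1/2})$. In particular, every single letter is light for large $n$, since it is a prefix with probability at least $\eta$.

We now use the stopping argument of Hoffmann-J\o rgensen \cite{H74}. Read a random word of length $\ell$, stop as soon as the word read is not light, and start afresh. The probability of stopping $r$ times is $O(J^{-r/2})$. If there are fewer stops, the word is a concatenation of at most $2r$ light words, because the last letter before each stop can be split off. Hence, except with probability $O(J^{-K-1})$, the family $\cS=\{\gamma_{m+1},\dots,\gamma_{m+j}\}$ can be cut into at most $2rj$ light segments.

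There are only $T^{O(1)}$ ways of cutting $\cS$ into at most $2rj$ segments $u_i$. By Lemma \ref{l-point}, w.o.p., all of them satisfy
\[
 -L^2\le\Gamma_{\cA_m}(\cS)\le\sum_i\Gamma_{\cA_m}(u_i)+O(L^2).
\]
Put $\theta'=3rj\theta$. Outside a set of values of $\cS$ of probability $J^{-K}$, we conclude that
\[
 \Prob\big(-L^2\le\Gamma_{\cA_m}(\cS)\le\theta'w_m\,\big|\,\cS\big)\ge1-2rj\beta-o(1).
\]
On this event, with $x=D_m^+/Y$,
\[
 -L^2/Y\le F_{m+j}-F_m\le e^{-x}\big(e^{\theta'(1+x)}-1\big)\le\theta'(1+x)e^{(1-x)/2}\le2\theta'.
\]
Since $\theta$ and $\beta$ can be arbitrarily small, (H2) follows.
\end{proof}

\subsection{Hellinger lengths and decoupling}

To pass from a polylogarithmic deficiency to a bounded one, we need to compare measures in total variation. For a random family $\cA$ and $v\in V$, define
\[
 N_\cA(v)=\E\|\nu_\cA-\nu_\cA(\cdot-v)\|_{\TV}.
\]
If the law of $\cA$ is translation invariant, then $N_\cA(p\cdot v)=N_\cA(v)$ for all $p\in B$. If $\cB$ is a part of a regular family $\cA$, then $\nu_\cA$ is a mixture of shifts of the measures $\nu_\cB$, and so $N_\cA\le N_\cB$.

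\begin{lem}\label{l-length}
Let $\cA=\cR\cup\{\gamma\}$ be regular with a translation invariant law. Suppose that $\gamma$ has length $a$ and that its word consists of independent $Q$-distributed letters, independent of $\cR$ and of the start of $\gamma$. Let $y\ge L$ satisfy $\Prob(D(\cR)>y)\ra0$. Let $\tau\le r\le a$ and $\kappa=\sqrt{yr/a}$.

Then there is a function $\|\cdot\|:G\ra[0,2]$ such that
\[
 \|gh\|\le\|g\|+\|h\|,\qquad\|g^{-1}\|=\|g\|,\qquad\max_{s\le r}\E\|X_s\|^2=O(\kappa^2).
\]
Moreover, whenever each $v_i\in V$ is conjugate in $G$ to $c_i$,
\begin{equation}\label{eq-N}
 N_\cA(v_1+\dots+v_k)\le\sum_{i=1}^k\big(\|c_i\|+O(\kappa)\big)+o(1).
\end{equation}
The error terms are uniform in $k$ and in the elements.
\end{lem}

\begin{proof}
Let $b$ be the start of $\gamma$, and let $\mathcal G$ be generated by $b$ and the marks of $\cR$. Modify $\nu_\cR$ by removing its mass on $\{|V|\nu_\cR>e^y\}$ and spreading that mass uniformly. The expected change in total variation is $o(1)$. Given $\mathcal G$, sample $S$ from the modified measure and put $Z=S\sigma(b)\in G$. Let $X$ be an independent walk.

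The conditional entropies $H(ZX_s\,|\,\mathcal G)$ are non-decreasing in $s$ and lie in $[\log|G|-3y,\log|G|]$. So there is a multiple $s\le a$ of $r$ with
\[
 H(ZX_{s+r}\,|\,\mathcal G)-H(ZX_s\,|\,\mathcal G)\le3\kappa^2.
\]
Let $\mu$ be the conditional law of $ZX_s$, and $\mu g$ its right translate by $g$. We use the Hellinger distance $d_H(\mu,\mu')=\|\sqrt\mu-\sqrt{\mu'}\|_2$. It dominates the total variation distance, and its square is at most the relative entropy. Define
\[
 \|g\|^2=\E\,d_H(\mu,\mu g)^2.
\]
Subadditivity and symmetry are immediate.

For $q\le r$, the expected relative entropy of $\mu g$ with respect to $\mu*Q^{(q)}$, where $g$ has law $Q^{(q)}$, equals the entropy increase from time $s$ to time $s+q$. It is thus at most $3\kappa^2$. Taking two independent copies $g,g'$, and noting that $g'g^{-1}$ has law $Q^{(2q)}$, we obtain $\E\|X_{2q}\|^2\le12\kappa^2$. With $q=1$, laziness shows that every letter has length $O(\kappa)$. This settles odd times as well.

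Let $\gamma'$ be the prefix of $\gamma$ of length $s$. Without the modification, $\mu$ conditioned on the coset $b'\in B$ is the law $\nu_{\cR\cup\{\gamma'\}}$ on that coset. Right multiplication by $c\in V$ shifts it by $b'\cdot c$. Averaging over $c=p\cdot v$ and using translation invariance, we find
\[
 N_\cA(v)\le N_{\cR\cup\{\gamma'\}}(v)\le\frac1{|B|}\sum_{p\in B}\|p\cdot v\|+o(1).
\]
The average on the right is subadditive in $v$ and invariant under conjugation. Since $\|\bar g\cdot c\|\le\|c\|+2\|g\|$, (\ref{eq-tau}) bounds its value at $c$ by $\|c\|+3\E\|X_\tau\|$. This gives (\ref{eq-N}).
\end{proof}

From here on, set
\[
 \ell=\lceil t_0/L^7\rceil,\qquad m_0=\lceil(1+3\delta)L^7\rceil,\qquad m_1=\lceil(1+4\delta)L^7\rceil.
\]
Let $\gamma$ be a free segment of length $m_0\ell+(m_0-1)\tau$. Cut it into a family $\cB$ of $m_0$ pieces of length $\ell$, alternating with a family $\cM$ of $m_0-1$ gaps of length $\tau$.

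\begin{lem}\label{l-decouple}
One has $\E\|\nu_\gamma-\nu_\cB(\cdot-S_\cM)\|_{\TV}\ra0$. Consequently, $D(\cB)-D(\gamma)\ra0$ in probability, and $N_\cB\le N_\gamma+o(1)$ uniformly on $V$.
\end{lem}

\begin{proof}
Remove the first and last $2\tau$ steps from every piece of $\cB$, and call the resulting family $\cO$. Proposition \ref{p-coarse} applies to its first $m_0-1$ segments. Hence Lemma \ref{l-length} applies to $\cO$, with $y=m_0L^3$, $a=\ell-4\tau$ and $r=\tau$. By (\ref{eq-sep}),
\[
 \kappa^2=O(L^{19}T_B/T)=O(L^{-21}),\qquad\text{so}\qquad m_0\kappa\ra0.
\]

Between consecutive segments of $\cO$ lie five blocks of $\tau$ steps, the central one being a gap. Let $u_i$ be the segment formed by the three central blocks at the $i$th junction. Replace every $u_i$ by a conditionally independent bridge $\tilde u_i$ with the same mark. The new segment $\tilde\gamma$ has the same mark and the same law as $\gamma$, and
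\[
 \xi(\tilde\gamma)=\xi(\gamma)+v,\qquad v=\sum_i\big(\xi(\tilde u_i)-\xi(u_i)\big).
\]
The $i$th summand is conjugate to $\tilde g_ig_i^{-1}$, where the products $g_i,\tilde g_i$ of $u_i,\tilde u_i$ each have law $Q^{(3\tau)}$.

Two independence properties hold up to negligible errors, by (\ref{eq-tau}). First, because of the second and fourth blocks, $\cM$ is independent of the marks of the $u_i$, and hence of $\tilde\gamma$. Second, because of the first and fifth blocks, $(u_i,\tilde u_i)_i$ is independent of the marks of $\cO$.

Condition on the marks of $\cO$ and on all the segments outside $\cO$, including the $\tilde u_i$. Then $\xi(\gamma)$ is distributed as a shift of $\nu_\cO$. Therefore the laws of
\[
 (\text{mark of }\gamma,\ \cM,\ \xi(\gamma))\qquad\text{and}\qquad(\text{mark of }\gamma,\ \cM,\ \xi(\tilde\gamma))
\]
are within $\E N_\cO(v)+o(1)$ in total variation, by the second property. By (\ref{eq-N}), this is $O(m_0\kappa)+o(1)=o(1)$.

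In the first triple, the conditional law of the last entry is $\nu_\cB(\cdot-S_\cM)$. In the second it is $\nu_\gamma$, up to a negligible error, by the first property. This proves the main assertion. The consequences follow from Markov's inequality and the triangle inequality.
\end{proof}

\subsection{Proofs of Theorems \ref{t-tight} and \ref{t-main}}

\begin{proof}[Proof of Theorem \ref{t-tight}]
Let $Y\ra\infty$. We apply Proposition \ref{p-threshold} with $J_1=m_0$ and $J=m_1$. Up to a negligible error, $\cB$ has the law of $\cA_{m_0}$. So (H1) follows from (\ref{eq-start}) and Lemma \ref{l-decouple}.

For (H2), cut off the last $a=\lfloor\delta t_0\rfloor$ steps of $\gamma$. What remains has length $\sim(1+2\delta)t_0$. It contains $\lceil L^3\rceil$ separated pieces to which Proposition \ref{p-coarse} applies, so its deficiency is at most $3L^6$ with probability tending to one. Lemma \ref{l-length}, with $y=3L^6$ and $r=\ell$, provides a length function with $\kappa^2=O(1/L)$. For $m\ge m_0$ we have $N_{\cA_m}\le N_{\cA_{m_0}}\le N_\gamma+o(1)$. Thus (\ref{eq-N}) holds for all these families $\cA_m$, uniformly in $m$.

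Fix $\beta>0$. Stopping at the first $s$ with $\|X_s\|>\beta$ gives
\[
 \Prob\Big(\max_{s\le\ell}\|X_s\|>\beta\Big)\,\min_{s\le\ell}\Prob(\|X_s\|\le\beta/2)\le\Prob(\|X_\ell\|>\beta/2).
\]
So the maximum exceeds $\beta$ with probability $O(1/L)$. Every letter has length $o(1)$. Restarting after each stop, we get $\Prob(\|X_\ell\|>2q\beta)=O(L^{-q})$ for every fixed $q$. As $\beta$ is arbitrary and $J=O(L^7)$, it follows that
\begin{equation}\label{eq-tail}
 \Prob(\|X_\ell\|>\beta)=o(J^{-K})\qquad\text{for all fixed }\beta,K.
\end{equation}

Let $\cS=\{\gamma_{m+1},\dots,\gamma_{m+j}\}$, with products $g_i$. Let $\cS'$ be a conditionally independent copy given the marks, with products $g_i'$, and write $\E'$ for the expectation over $\cS'$. Then
\[
 \nu_{\cA_m\cup\cS}(u+S_\cS)=\E'\nu_{\cA_m}(u+S_\cS-S_{\cS'}).
\]
Moreover, $S_\cS-S_{\cS'}$ is a sum of conjugates of the elements $g_i(g_i')^{-1}$. Therefore
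\begin{align*}
 \E\big[\,|e^{D_{m+j}-D_m}-1|\ \big|\ \cS\big]&\le2\E'N_{\cA_m}(S_\cS-S_{\cS'})\\
 &\le2\sum_{i=1}^j\big(\|g_i\|+\E'\|g_i'\|\big)+o(1).
\end{align*}
Both $g_i$ and $g_i'$ are distributed as $X_\ell$, and $\|\cdot\|\le2$. By (\ref{eq-tail}) and Markov's inequality, the right side is below any fixed positive constant, except with probability $o(J^{-K})$. Since $|F_{m+j}-F_m|\le|D_{m+j}-D_m|$, this proves (H2).

We conclude that $\Prob(D_{m_1}>Y)\ra0$. Put $t_1=m_1(\ell+\tau)\sim(1+4\delta)t_0$. A free segment of length $t_1$ has a part distributed as $\cA_{m_1}$, up to a negligible error. By Lemma \ref{l-point}(a), its deficiency exceeds $2Y$ with probability tending to zero. Now use (\ref{eq-start}) and replace $Y$ by $Y/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Clearly (i) implies (ii). Under (ii), (\ref{eq-standard}) gives $t_n=O(T)$ and $(1-\lambda)^{\lceil a't_n\rceil}\ra0$. As $T\ra\infty$, this yields (iii). Next, (iii) implies (iv) by Proposition \ref{p-ds}, since passing to a quotient does not decrease the spectral gap.

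For any $Y\ra\infty$, Theorem \ref{t-tight} provides a decomposition
\begin{equation}\label{eq-split}
 Q^{(t_1)}=Q'+Q'',\qquad Q',Q''\ge0,\qquad|G|Q'\le e^Y,\qquad Q''(G)\ra0.
\end{equation}

Assume (iii), and take $Y=\sqrt{T\lambda}$. The normalized measure $Q'$ is at $L^2(U)$-distance $O(e^{Y/2})$ from $U$. After $\lceil Y/\lambda\rceil=o(T)$ further steps, this distance is $O(e^{-Y/2})$. Hence $T(\epsilon)\le t_1+o(T)$, and
\[
 T(\epsilon)-T(1-\epsilon)\le5\delta T+o(T).
\]
Since $\delta$ and $\epsilon$ are arbitrary, (i) follows.

Suppose finally that (iii) fails, and pass to a subsequence on which $T\lambda$ is bounded. Then $(1-\lambda)^{t_1}\ge c>0$. Let $M_n$ be the multiplicity of the eigenvalue $1-\lambda$. In (\ref{eq-split}), convolution by $Q''$ has operator norm $o(1)$. Convolution by $Q'$ has squared Hilbert--Schmidt norm $|G|\sum_xQ'(x)^2\le e^Y$. Testing on an orthonormal basis of the eigenspace gives
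\[
 M_n(c-o(1))^2\le e^Y.
\]
If $M_n$ were unbounded, the choice $Y=\frac12\log M_n$ along a further subsequence would be contradictory. So $M_n\le M$ for some fixed $M$.

The group $G$ acts on the eigenspace by left translations. Let $G'\subset\mathrm{GL}_M(\mathbb C)$ be its image. The eigenfunctions factor through $G'$, so the walk on $G'$ also has spectral gap $\lambda$. By (\ref{eq-standard}), the diameter of $G'$ is at least $\sqrt{\eta/\lambda}\ge c'\sqrt T$. By Jordan's theorem, $G'$ has an abelian subgroup of index bounded in terms of $M$. Lemma \ref{l-va} then shows that it has moderate growth with fixed constants. Thus (iv) fails, and the last assertion is proved as well.
\end{proof}

\appendix

\section{Auxiliary results}

The first lemma is a weak form of the level-$k$ inequalities of \cite{KLLM,KLM}. We include a proof of the version that is used.

\begin{lem}\label{l-global}
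Let $f$ be a function on a finite product probability space with $|f|\le1$. Suppose that $\E[f^2\,|\,x_I]\le\beta$ for all sets $I$ of at most $k'$ coordinates and all values $x_I$. Then
\[
 \|f^{\le k}\|_2^2\le8^k(\beta+4^{-k'})^{1/4}\,\Prob(f\ne0).
\]
\end{lem}

\begin{proof}
Let $P_r$ multiply the Efron--Stein component $f_I$ by $r^{|I|}$. Put $\partial_I=\prod_{i\in I}(1-\E_i)$, where $\E_i$ averages over the $i$th coordinate. We claim that every function $h$ with values in a Hilbert space satisfies
\begin{equation}\label{eq-hyper}
 \|P_{1/2}h\|_4^4\le\sum_I\E\Big[\big(\E[\,|\partial_Ih|^2\,|\,x_I]\big)^2\Big].
\end{equation}
For one coordinate, write $h=a+e$ with $a$ constant and $\E e=0$. Expanding, and using $2|a||e|^3\le|a|^2|e|^2+|e|^4$, we get
\[
 \E|a+e/2|^4\le|a|^4+\tfrac74|a|^2\E|e|^2+\tfrac5{16}\E|e|^4\le(\E|h|^2)^2+\E|e|^4.
\]
In general, apply this in the last coordinate and use induction on each of the two terms. In the first term, regard $h$ as taking values in $L^2$ of the last coordinate. This proves (\ref{eq-hyper}).

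Take $h=P_{1/4}f$. For fixed $x_I$, the function $\partial_Ih$ is $4^{-|I|}$ times an $L^2$-contraction applied to $\partial_If$. The latter is a signed sum of $2^{|I|}$ partial averages of $f$. By Jensen's inequality, $\E[(\partial_Ih)^2\,|\,x_I]$ is at most $\beta$ if $|I|\le k'$, and at most $4^{-|I|}$ in any case. Also
\[
 \sum_I\|\partial_Ih\|_2^2=\sum_I8^{-|I|}\|f_I\|_2^2\le\Prob(f\ne0).
\]
Hence $\|P_{1/8}f\|_4^4\le(\beta+4^{-k'})\Prob(f\ne0)$. To finish, note that
\[
 \|f^{\le k}\|_2^2\le8^k\langle f,P_{1/8}f\rangle\le8^k\,\Prob(f\ne0)^{3/4}\|P_{1/8}f\|_4.\qedhere
\]
\end{proof}

\begin{lem}\label{l-bregman}
Let $0<\alpha\le1/2$ and $\psi(x)=\min\{x,1\}^\alpha$, with right derivative $\psi'\ge0$. For $a,b>0$ and $\Delta=\psi(a)-\psi(b)$,
\[
 \Delta+\psi'(a)(b-a)\ge\frac{\Delta^2}{4(\alpha+|\Delta|)}.
\]
\end{lem}

\begin{proof}
If $a\ge1$, the left side equals $|\Delta|$. Let $a<1$. Replacing $b$ by $\min\{b,1\}$ does not increase the left side and leaves $\Delta$ unchanged. So let $b\le1$, and write $b=a(1+v)^{1/\alpha}$. Then $|\Delta|=a^\alpha|v|$, and the left side is $a^\alpha h(v)$, where
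\[
 h(v)=\alpha\big((1+v)^{1/\alpha}-1\big)-v.
\]
The derivative $h'(v)=(1+v)^{1/\alpha-1}-1$ has the sign of $v$. For $v\ge0$, Bernoulli's inequality gives $h'(v)\ge v/(2\alpha)$. For $v<0$, we have $|h'(v)|\ge1-e^{-|v|/(2\alpha)}$. In both cases $|h'(v)|\ge|v|/(2\alpha+|v|)$. Integrating gives $h(v)\ge v^2/(4\alpha+4|v|)$, and the claim follows since $a^\alpha\le1$.
\end{proof}

\begin{lem}\label{l-va}
If $G$ has an abelian subgroup $H$ of index at most $k$, then $G$ has $(A,d)$-moderate growth with $A,d$ depending only on $k$ and $|E|$.
\end{lem}

\begin{proof}
Choose right coset representatives $R\subset E^{k-1}$ with $id\in R$, and let $\Sigma=H\cap E^{2k-1}$. Then $RE\subset\Sigma R$, so $G=E^\rho\subset\Sigma^\rho R$. Let $1\le m\le\rho$, $m'=\lfloor m/(2k)\rfloor$ and $q=\lfloor m'/|\Sigma|\rfloor+1$. An element of $\Sigma^\rho$ has the form $\prod_{s\in\Sigma}s^{n_s}$ with $0\le n_s\le\rho$. Dividing each $n_s$ by $q$ with remainder, we cover $\Sigma^\rho$ by $(\rho/q+1)^{|\Sigma|}$ translates of $\Sigma^{m'}\subset E^m$. Since $q\ge m/(2k|\Sigma|)$, we obtain $|G|\le A(\rho/m)^{|\Sigma|}|E^m|$, as required.
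\end{proof}

\end{document}
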